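\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\APerf}{APerf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\cn}{\mathrm{cn}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
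\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}

\title{Tannaka duality for higher Artin stacks in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which quasi-compact quasi-separated spectral Artin $n$-stacks satisfy Tannaka duality. They are those whose fundamental groups are affine and whose higher homotopy groups are unipotent and, in positive characteristic, \'etale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A morphism of stacks $f:Y\to X$ gives rise to a functor $f^*:\QCoh(X)^\cn\to\QCoh(Y)^\cn$ between categories of connective quasicoherent sheaves. It is symmetric monoidal and preserves colimits; we call such functors \emph{tensor functors}. Tannaka duality for $X$ is the assertion that morphisms into $X$ and tensor functors are the same thing. Following work of Lurie \cite{DAGVIII,SAG}, Bhatt \cite{Bhatt} and Bhatt--Halpern-Leistner \cite{BHL}, Stefanich proved:

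\begin{theorem}[{\cite[theorem 1.0.3]{Ste}}]\label{stefanich}
Let $X$ be a quasi-compact spectral geometric stack with quasi-affine diagonal. For every spectral geometric stack $Y$, pullback identifies $\Hom(Y,X)$ with the space of tensor functors $\QCoh(X)^\cn\to\QCoh(Y)^\cn$.
\end{theorem}

Some condition on the diagonal is needed, since for example $K(\GG_m,2)$ has the same sheaves as a point. Quasi-affineness, however, excludes every stack with a nontrivial higher homotopy group. Beyond it, Hall and Rydh \cite{HR} proved a duality theorem for coherent sheaves when $X$ is a noetherian $1$-stack with affine stabilizers and $Y$ is locally excellent, and showed that the stabilizers have to be affine. For higher stacks there are results on coaffine stacks and gerbes over a field of characteristic zero, due to Lurie \cite{DAGVIII}; see also \cite{Wal}. In other characteristics, Nuiten, To\"en and Vezzosi \cite{NTV} point to obstructions to a theory based on tensor functors alone. They obtain a duality for gerbes by passing to the richer structure of a $\Theta$-category, which is also used in \cite{MS} for stacks with quasi-affine diagonal.

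In this paper we keep the formulation of theorem \ref{stefanich} and find its exact range of validity among Artin stacks over the sphere spectrum. Recall that a field valued point $x$ of an Artin $n$-stack $X$ has homotopy groups $\pi_i(X,x)$, $i\geq1$, which are group schemes of finite type.

\begin{theorem}\label{main}
Let $X$ be a spectral Artin $n$-stack which is quasi-compact, with quasi-compact iterated diagonals, and let $X^\sharp$ be the associated geometric stack. The following are equivalent:
\begin{enumerate}[\normalfont(1)]
\item For every spectral geometric stack $Y$, pullback identifies $\Hom(Y,X^\sharp)$ with the space of tensor functors $\QCoh(X)^\cn\to\QCoh(Y)^\cn$.
\item For every field $k$ and every $x:\Spec k\to X$:
\begin{enumerate}[\normalfont(a)]
\item $\pi_1(X,x)$ is affine;
\item $\pi_i(X,x)$ is unipotent for all $i\geq2$;
\item if $k$ has positive characteristic, $\pi_i(X,x)$ is \'etale for all $i\geq2$.
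\end{enumerate}
\end{enumerate}
\end{theorem}

Neither stack is assumed to be noetherian or to have truncated structure sheaf, and no tameness is required of the functors. Conditions (a) and (b) are those defining the special stacks of To\"en \cite{ToenG}, and one might expect them to be sufficient. The theorem says that this is false in every positive characteristic, and that (c) is the only further obstruction. Our proof detects this obstruction on affine test schemes which need not be classical.

\begin{example}
Let $P$ be a commutative group scheme of finite type over a field of characteristic $p$, and let $n\geq2$. Duality holds for $K(P,n)$ exactly when $P$ is a finite \'etale $p$-group. Thus it holds for $K(\ZZ/p,n)$, and fails for $K(\GG_a,n)$ and $K(\alpha_p,n)$. Over the sphere spectrum it fails for $K(\ZZ/p,n)$, but holds for $K(P,n)$ if $P$ is the \'etale sheaf with stalk $\ZZ/p$ at the prime $p$ and stalk zero elsewhere.
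\end{example}

There is also a relative form, which contains theorem \ref{stefanich} as the case $X=S$.

\begin{corollary}\label{relative}
Let $X\to S$ be a map of spectral geometric stacks, where $S$ is quasi-compact with quasi-affine diagonal. Suppose that for some faithfully flat map $\Spec R\to S$ the base change $X_R$ is the geometric stack associated to an Artin stack satisfying the conditions of theorem \ref{main}. Then Tannaka duality holds for $X$.
\end{corollary}

The proof of theorem \ref{stefanich} uses that pushforward along the diagonal has finite cohomological dimension. This fails already for $K(\ZZ/p,2)$. We follow instead the plan of Hall and Rydh, which is to stratify $X$ by gerbes and glue. Two ingredients let us do this over arbitrary rings. The first is a completion statement for transformations from an arbitrary tensor functor to a pullback functor (proposition \ref{completion}). The second is a gluing argument which reduces to valuation rings by blowing up ideals with two generators (proposition \ref{gluing}). On the strata we use theorem \ref{stefanich} and, in characteristic $p$, a theorem of Mandell. The necessity of (c) comes from the higher homotopy of the $E_\infty$ cotangent complex of the affine line.

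\subsection{Conventions and notation}

Categories are $\infty$-categories and gradings are homological. A ring is a connective $E_\infty$-ring, and ordinary rings are called discrete. A map of rings is fppf if it is faithfully flat and almost of finite presentation.

\emph{Artin stacks} form the smallest class of fppf sheaves on rings which contains the affine schemes, and contains $X$ whenever there is an effective epimorphism $U\to X$ with $U$ affine such that $U\times_XU$ is an Artin stack, flat and almost of finite presentation over $U$. We call $U$ an atlas. Thus quasi-compactness of $X$ and of its iterated diagonals is part of the definition. The fpqc sheafification $X^\sharp$ is a geometric stack in the sense of \cite{Ste}, and has the same quasicoherent sheaves.

We call $X$ classical if it has a discrete atlas, and write $X^\cl\to X$ for the classical truncation, which is an affine morphism. We call $X$ an $n$-stack if its values on discrete rings are $n$-truncated. Homotopy sheaves and Postnikov truncations are formed in fppf sheaves on discrete rings. Unipotent groups are affine by convention. For classical stacks, smoothness, finite presentation and base change have their classical meanings, and we use the usual limit arguments for objects of finite presentation.

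A functor on rings is \emph{cohesive} if it preserves limits of Postnikov towers, and pullbacks $A_0\times_{A_{01}}A_1$ along maps which on $\pi_0$ are surjective with nilpotent kernel. A \emph{gluing square} is the square formed by $A$, $A'$, $A[1/t]$ and $A'[1/t]$, where $t\in\pi_0A$ and $A\to A'$ induces an equivalence on cofibers of multiplication by $t$. We use the following standard facts.
\begin{itemize}
\item Classical Artin stacks have smooth atlases. So do Artin stacks over $\QQ$, and the latter are cohesive \cite{ToenD,TV}.
\item An Artin stack whose homotopy groups at field valued points are all \'etale is a spectral Deligne--Mumford stack. Such stacks are cohesive \cite[chapter 17]{SAG}.
\item The functor $R\mapsto\Mod_R^\cn$ is a cohesive fpqc sheaf, and $R\mapsto\Mod_R$ sends gluing squares to pullbacks \cite[sections D.6, 16.2, 19.2 and 7.4]{SAG}.
\end{itemize}

\section{Tensor functors}

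This section collects what we need about tensor functors before any global condition is placed on the homotopy groups. We treat immersions in \ref{ss stack}, completions in \ref{ss completions}, and fibrations in Eilenberg--MacLane stacks in \ref{ss EM}.

\subsection{The stack of tensor functors}\label{ss stack}

For an Artin stack $X$, let $X^\otimes(R)$ be the space of tensor functors $\QCoh(X)^\cn\to\Mod_R^\cn$. Then $X^\otimes$ is a cohesive fpqc sheaf, and there are maps $X\to X^\sharp\to X^\otimes$. Given $F\in X^\otimes(R)$, we also write $F$ for its stabilization, and $F_A$ for its extension of scalars to an $R$-algebra $A$. Given $X'\to X$, we say that $F$ \emph{lifts to $X'$} if it comes from $X'^\otimes(R)$. We write $\Nat^\otimes$ for spaces of transformations of lax symmetric monoidal functors.

\begin{definition}
The stack $X$ (resp.\ $X^\sharp$) is \emph{Tannakian} if its map to $X^\otimes$ is an equivalence. A morphism $X'\to X$ is \emph{Tannakian} if $X'=X\times_{X^\otimes}X'^\otimes$.
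\end{definition}

Both sides of theorem \ref{main}(1) send colimits in $Y$ to limits, so that assertion means that $X^\sharp$ is Tannakian. Tannakian morphisms are closed under composition, and the defining pullback persists after fpqc sheafification. Suppose that $X'\to X$ is Tannakian. If $X$ or $X^\sharp$ is Tannakian, so is $X'$ or $X'^\sharp$ respectively. If $X'$ is Tannakian, the fibers of $X\to X^\otimes$ and $X^\sharp\to X^\otimes$ over any functor which lifts to $X'$ are contractible.

\begin{lemma}\label{qaff}
An Artin stack $X$ with quasi-affine diagonal is Tannakian, and every monoidal transformation between points of $X^\otimes(R)$ is invertible.
\end{lemma}
\begin{proof}
Let $U$ be an atlas. Since $U\times_XU$ is an fpqc sheaf, $X\to X^\sharp$ is a monomorphism. By descent $U\to X^\sharp$ is quasi-affine and fppf, so $X=X^\sharp$. Now use theorem \ref{stefanich}, and the fact that $X(R)$ embeds fully faithfully in the category of tensor functors \cite[theorem 9.2.0.2]{SAG}.
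\end{proof}

\begin{lemma}\label{immersions}
Affine morphisms and quasi-compact open immersions are Tannakian.
\end{lemma}
\begin{proof}
If $X'=\Spec_X\Bcal$, sheaves on $X'$ are $\Bcal$-modules, so a lift of $F\in X^\otimes(R)$ is an algebra map $F(\Bcal)\to R$. For $F=x^*$ this is a lift of $x$.

For an open immersion $j:X'\to X$, put $\Kcal=j_*\Ocal_{X'}$ and let $\Ccal$ be the fiber of $\Ocal_X\to\Kcal$. Then $\QCoh(X')$ is the symmetric monoidal localization of $\QCoh(X)$ which kills $\Ccal$, and each connective sheaf on $X'$ has a connective extension. Hence $X'^\otimes$ is the subsheaf of $X^\otimes$ where $F(\Ccal)=0$. Finally, $x^*\Ccal=0$ if and only if $x$ factors through $X'$.
\end{proof}

The next lemma is a form of the tensor localization used in \cite{BC,HR}.

\begin{lemma}\label{locus}
Let $Z$ be a finitely presented closed substack of a classical Artin stack $X$, with complement $X'$. Let $R$ be discrete, let $F\in X^\otimes(R)$, and write $\pi_0F(\Ocal_Z)=R/J$. Then $F_{R/J}$ lifts to $Z$, and $F$ lifts to $X'$ if $J=R$. Moreover, some finitely generated ideal $J_0\subseteq J$ contains a power of $J$.
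\end{lemma}
\begin{proof}
The first claim is clear. Let $I$ be the ideal of $Z$, and let $\Kcal,\Ccal$ be as above. The complex $\Ccal$ is bounded, and its homology sheaves are unions of subsheaves killed by powers of $I$. Since $\pi_0F(\Ocal_X/I^m)=R/J^m$, each element of $\pi_*F(\Ccal)$ is killed by a power of $J$. This gives the second claim.

From $\Kcal\otimes\Ocal_Z=0$ we get $F(\Kcal)\otimes_RR/J=0$. The unit of this algebra vanishes already over $R/J_0$ for some finitely generated $J_0\subseteq J$. Then $F_{R/J_0}(\Ccal)=R/J_0$, so $1\in R/J_0$ is killed by a power of $J$.
\end{proof}

\begin{lemma}\label{nil}
Let $\varphi$ be a map of cohesive functors on $A$-algebras and $I\subseteq\pi_0A$ a nilpotent ideal. If $\varphi$ is an equivalence on all $\pi_0A/I$-algebras, it is an equivalence.
\end{lemma}
\begin{proof}
A square-zero extension $A''\to A'$ is a pullback $A'\times_{A'\oplus N[1]}A'$. Base changing this square shows that if $\varphi$ is an equivalence on $A'$-algebras then it is one on $A''$-algebras. This covers all truncated $A$-algebras, and we conclude with Postnikov towers.
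\end{proof}

\subsection{Completions}\label{ss completions}

The following result assumes nothing about $F$, and does not require $\QCoh(X)$ to have generators of finite type.

\begin{proposition}\label{completion}
Let $R=\lim R_m$ be the limit of a tower of rings whose transitions are surjective on $\pi_0$. Let $X$ be an Artin stack, $F\in X^\otimes(R)$ and $x\in X(R)$. Then
\[
\Nat^\otimes(F,x^*)=\lim_m\Nat^\otimes(F_{R_m},x^*_{R_m}).
\]
\end{proposition}
\begin{proof}
The right hand side is $\Nat^\otimes(F,Cx^*)$, where $C(N)=\lim R_m\otimes_RN$. The functor $C$ is exact and preserves connective modules, and $\mathrm{id}\to C$ is an equivalence on perfect modules.

Let $\mathcal M_d=(\Mod_R^\cn)_{\leq d}$, with the truncated tensor product. For $H\in\{\mathrm{id},C\}$, the functor $\tau_{\leq d}H$ descends to a lax symmetric monoidal endofunctor $H_d$ of $\mathcal M_d$. Likewise $F$ and $x^*$ induce tensor functors $F_d,x_d^*:\QCoh(X)^\cn_{\leq d}\to\mathcal M_d$. The right adjoint $\rho_d=\tau_{\geq0}x_*$ of $x_d^*$ is lax symmetric monoidal, and passage to mates gives
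\[
\Nat^\otimes(F,Hx^*)=\lim_d\Nat^\otimes(F_d,H_dx_d^*)=\lim_d\Nat^\otimes(F_d\rho_d,H_d).
\]
Since $x$ and its iterated diagonals are quasi-compact, $\rho_d$ preserves filtered colimits, and hence so does $F_d\rho_d$.

Now $\mathcal M_d$ is compactly generated. Its compact objects are the retracts of truncations of connective perfect modules, and they form a symmetric monoidal subcategory. Therefore $F_d\rho_d$ is the operadic left Kan extension of its restriction to compact objects, and $\Nat^\otimes(F_d\rho_d,H_d)$ depends only on the restriction of $H_d$ to them. On these objects $\mathrm{id}\to C_d$ is an equivalence.
\end{proof}

Our second result on completions is proved as in \cite{Bhatt,BHL}.

\begin{proposition}\label{noetherian}
Let $W$ be a classical noetherian Artin stack which is Tannakian.
\begin{enumerate}[\normalfont(1)]
\item $W$ preserves limits of towers of rings whose transitions are surjective with nilpotent kernel on $\pi_0$.
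\item $W$ sends gluing squares to pullbacks.
\item Let $Y$ be a classical scheme, proper over a complete noetherian local ring, and let $Y_m$ be the infinitesimal neighborhoods of its closed fiber. Then $W(Y)=\lim W(Y_m)$.
\end{enumerate}
Parts {\normalfont(1)} and {\normalfont(2)} also hold for every stack affine over $W$.
\end{proposition}
\begin{proof}
Every sheaf in the heart of $\QCoh(W)$ is the union of its coherent subsheaves, and truncations of almost perfect complexes are compact in $\QCoh(W)^\cn_{\leq d}$. It follows that $\Ind(\APerf(W)^\cn)\to\QCoh(W)^\cn$ is an equivalence on $d$-truncated objects for all $d$. Since $\Mod_R^\cn$ is complete, $W^\otimes(R)$ is the space of right exact symmetric monoidal functors $\APerf(W)^\cn\to\Mod_R^\cn$. These are all pullback functors, so they land in $\APerf(R)^\cn$. It thus suffices to prove (1)--(3) for the functor $\APerf(-)^\cn$.

For (1), let $A=\lim A_m$. Full faithfulness holds because $M=\lim A_m\otimes_AM$ for almost perfect $M$. Given a compatible system $M_m$, finitely many elements of $\pi_0\lim M_m$ generate $\pi_0M_1$, and hence every $\pi_0M_m$. The resulting cofibers form a compatible system of $1$-connective almost perfect modules. Iterating, we construct an almost perfect $A$-module which induces the $M_m$.

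For (2), suppose that $A'\otimes_AM$ and $M[1/t]$ are connective and almost perfect. Then $M$ is $(-1)$-connective. For coconnective $N$, the fiber of $N\to N[1/t]$ is naturally a coconnective $A'$-module. Hence $\Hom_A(M,-)$ preserves filtered colimits of coconnective modules, and $M$ is almost perfect. By Nakayama's lemma $\pi_{-1}M=0$.

Part (3) is Grothendieck's existence theorem for almost perfect complexes \cite[section 8.5]{SAG}. The last assertion holds because spaces of algebra maps preserve limits in the target.
\end{proof}

\subsection{Eilenberg--MacLane fibrations}\label{ss EM}

In characteristic zero the following is a relative version of results of \cite[section 4]{DAGVIII}.

\begin{proposition}\label{EM}
Let $f:Y'\to Y$ be a map of classical Artin stacks whose base change to an atlas $S$ of $Y$ is $K(P,i)\times_kS$, where $i\geq2$ and $S$ lies over $k$. Assume either that $k=\QQ$ and $P=\GG_a^r$, or that $k=\FF_p$ and $P$ is a finite abelian $p$-group. Then $f$ is Tannakian. Moreover, a monoidal transformation between points of $Y'^\otimes(R)$ is invertible if its restriction along $f^*$ is.
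\end{proposition}
\begin{proof}
Put $K=K(P,i)$ and $B=\Gamma(K,\Ocal)$. This is a coconnective $E_\infty$-algebra with $\pi_0B=k$ and $\pi_{-1}B=0$. We first claim that
\begin{equation}\label{points}
K(R)=\Hom_{\mathrm{CAlg}_k}(B,R)
\end{equation}
for every connective $k$-algebra $R$. For $k=\QQ$ this holds because $B$ is free on $\QQ^r[-i]$.

For $P=\ZZ/p$ we use Mandell's theorem \cite[theorem 6.2]{Man}: if $E$ is the free $E_\infty$-algebra on $\FF_p[-i]$, then $B$ is the pushout of the augmentation $E\to\FF_p$ along the map $E\to E$ given by the operation $1-P^0$. So the right hand side of \eqref{points} is the fiber of $1-P^0$ on $\Omega^\infty(R[i])$. The operation $P^0$ is the Frobenius on $\pi_0R$, and vanishes on $\pi_jR$ for $j>0$ by instability. The fiber is therefore an $i$-truncated sheaf, and by the Artin--Schreier sequence its only nonzero homotopy sheaf is $\ZZ/p$ in degree $i$. This proves \eqref{points} for $\ZZ/p$. In general $K(P,i)$ is the fiber of a map $K(P',i)\to K(\ZZ/p,i+1)$ with $P'$ smaller, and we induct using the Eilenberg--Moore theorem.

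Let $\Bcal=f_*\Ocal_{Y'}$ and let $L:\Mod_\Bcal(\QCoh(Y))\to\QCoh(Y')$ be left adjoint to $f_*$. We claim the following.
\begin{enumerate}[(i)]
\item If $N$ is coconnective, then so is $LN$, and $N\to f_*LN$ is an equivalence.
\item If $M$ is bounded above and $f_*M$ is coconnective, then $M$ is coconnective.
\end{enumerate}
On bounded above objects $f_*$ commutes with flat base change, so we may take $Y=S$. Forgetting the action of $\Ocal(S)$, we may take $S=\Spec k$. As $K$ is simply connected, the heart of $\QCoh(K)$ consists of sums of copies of $\Ocal$, which gives (ii).

Assertion (i) holds for sums of copies of $B[-j]$ with $j\geq0$. It is stable under extensions and filtered colimits, because $f_*$ preserves filtered colimits of coconnective objects. Every coconnective $N$ is built in this way: since $\pi_{-1}B=0$, the cofiber of $B\otimes_k\pi_0N\to N$ lies in degrees $\leq-1$, and we iterate.

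Give $\Mod_\Bcal(\QCoh(Y))$ the t-structure generated by the free modules on connective sheaves. It is compatible with tensor products and right complete, and coconnectivity is detected in $\QCoh(Y)$. By (i) and (ii), $L$ is t-exact and is an equivalence on bounded above objects. Since $\Mod_R^\cn$ is complete, $Y'^\otimes(R)$ is thus the space of right t-exact tensor functors $\Mod_\Bcal(\QCoh(Y))\to\Mod_R$. This is the space of pairs of a point $F\in Y^\otimes(R)$ and an algebra map $F(\Bcal)\to R$.

If $F$ comes from $S(R)$, then \eqref{points} identifies these algebra maps with lifts to $Y'$. By descent, $f$ is Tannakian. Finally, a transformation which is invertible on the image of $f^*$ is invertible on the image of $L$, hence on truncated objects, and hence on all connective objects.
\end{proof}

\section{Stratifications}

To\"en \cite{ToenG} showed that Artin stacks of finite type are stratified by total gerbes. In \ref{ss gerbes} we construct finitely presented stratifications of this kind without finiteness hypotheses. In \ref{ss devissage} we turn them into an induction principle for tensor functors.

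\subsection{Total gerbes}\label{ss gerbes}

\begin{definition}
A classical Artin stack $Z$ is a \emph{total gerbe} if its homotopy sheaves $\pi_i$, $i\geq1$, at every point with values in a discrete ring are flat group algebraic spaces of finite presentation, and $\pi_0Z$ is a quasi-affine scheme. A \emph{restriction} of $Z$ is its base change to a finitely presented locally closed subscheme of $\pi_0Z$.
\end{definition}

If $X$ is a classical $n$-stack with $n\geq1$, its top homotopy sheaf $\pi_n$ is a finitely presented group algebraic space over $X$. When this group is flat, $X\to\tau_{\leq n-1}X$ is fppf locally of the form $K(\pi_n,n)$, and $\tau_{\leq n-1}X$ is again an Artin stack.

The proof of the next result uses content ideals, an idea of Raynaud--Gruson which Rydh \cite{Rydh} applied to $1$-stacks.

\begin{proposition}\label{gerbes}
Every point $x$ of a classical Artin stack $X$ lies in a finitely presented locally closed substack which is a total gerbe.
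\end{proposition}
\begin{proof}
Let $X$ be an $n$-stack. For $n=0$ this is the usual stratification of an algebraic space by schemes. For $n\geq1$ it suffices to find a finitely presented locally closed $Z\ni x$ over which $\pi_n$ is flat, since we may then apply induction to $\tau_{\leq n-1}Z$ and pull back.

Choose smooth atlases $q:U\to X$ and $V\to U\times_XU$, with projections $s_1,s_2:V\to U$. Let $C$ range over the subsets of $|X|$ which contain $x$ and are differences of two quasi-compact opens. The set $\bigcap q^{-1}C$ is nonempty and pro-constructible, so it contains a point $u$ with no proper generization in it. By noetherian approximation and generic freeness, there is a finitely presented locally closed affine subscheme $S\subseteq U$ containing $u$, over which $\pi_n$ is flat and $s_{1*}\Ocal_V$ is free.

The sets $U'\cap q^{-1}C$, with $U'$ a quasi-compact open neighborhood of $u$, have intersection $\{u\}$. By compactness of the constructible topology, one of them lies in $S$. After shrinking $U'$ we may assume that $C\cap q(U')$ is closed in $X'=q(U')$, and we replace $C$ by this intersection. We have $x\in X'$, since otherwise $X\setminus X'$ would be one of the sets $C$. Choose a finitely presented closed subscheme $D\subseteq q^{-1}X'$ with support $q^{-1}C$. The reduced structure is the limit of such $D$, so we may arrange that $D\cap U'$ factors through $S$.

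Let $Z\subseteq X'$ be the subsheaf, on discrete rings, of those $T\to X'$ for which $U\times_XT\to U$ factors through $D$. Then $Z\times_XU'$ is the subfunctor of $D\cap U'$ over which the ideal of $s_2^{-1}D$ vanishes. This ideal is of finite type in an algebra which is free over $D\cap U'$. Hence $Z\times_XU'$ is locally cut out by the finitely many coordinates of its generators. It contains $(D\cap U')_{\mathrm{red}}$, because $s_1$ is smooth. By descent, $Z$ is a finitely presented closed substack of $X'$ with support $C$. Its cover $Z\times_XU'$ factors through $S$, so $\pi_n$ is flat over $Z$.
\end{proof}

\begin{corollary}\label{filtration}
Let $X$ be a classical Artin stack covered by finitely presented locally closed total gerbes, and let $X^\circ\subseteq X$ be a quasi-compact open. There are quasi-compact opens $\emptyset=X_0\subseteq\dots\subseteq X_r=X$, one of which is $X^\circ$, and finitely presented closed substacks $Z_j\subseteq X_j$ with complement $X_{j-1}$, such that each $Z_j$ is a restriction of a member of the cover.
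\end{corollary}
\begin{proof}
By compactness we may take the cover to be finite. Choose a finite lattice of quasi-compact opens which contains $\emptyset$, $X^\circ$ and $X$, and such that each member of the cover is a difference of two of its elements. Let $(X_j)$ be a maximal chain in it. Each $X_j\setminus X_{j-1}$ is a constructible locally closed subset of a member $Z$ of the cover. As $|Z|=|\pi_0Z|$, it is the support of a restriction of $Z$.
\end{proof}

\begin{definition}
An Artin stack satisfying (a), (b) and (c) of theorem \ref{main} is of \emph{rational type} if it lies over $\QQ$. It is of \emph{\'etale type} if its groups $\pi_i$, $i\geq2$, are \'etale at all field valued points. It is \emph{pure} if it is of one of these two types.
\end{definition}

Call a total gerbe $Z$ \emph{split} if some fppf cover $S\to\pi_0Z$, with $S$ affine, lifts to a point $z\in Z(S)$ with the following properties. The group $\pi_1(Z,z)$ is affine. For each $i\geq2$, the group $\pi_i(Z,z)$ is trivial, or is $\GG_a^r$ with $S$ over $\QQ$, or is a constant finite $p$-group with $S$ over $\FF_p$.

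Applying lemma \ref{qaff} to $\tau_{\leq1}Z$ and proposition \ref{EM} to the Postnikov tower, we see that a split total gerbe is Tannakian, and that all monoidal transformations between points of $Z^\otimes(R)$ are invertible.

\begin{corollary}\label{split}
Let $X$ be a pure classical Artin stack.
\begin{enumerate}[\normalfont(1)]
\item $X$ has a filtration as in corollary \ref{filtration} in which every $Z_j$ is split.
\item Let $S=\lim S_\alpha$ be a cofiltered limit of classical noetherian schemes with affine transitions, over $\QQ$ if $X$ is of rational type. Suppose that $X$ is the base change to $S$ of a compatible system of finitely presented Artin stacks $X_\alpha\to S_\alpha$. Then $X_\alpha$ is pure for large $\alpha$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $x$ be a point of a total gerbe $Z$ at which (a), (b) and (c) hold. Assume that $Z$ lies over $\QQ$, or that the higher homotopy groups at $x$ are \'etale. Over a finite extension of the residue field of $\pi_0Z$ at $x$, there is a point of $Z$ whose homotopy groups have the required form. Spreading out, we find a split restriction of $Z$ containing $x$. This proves (1).

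It also shows that the set of points of $X_\alpha$ where the conditions for the given type hold is a union of constructible sets. The complements, pulled back to compatible atlases, form an inverse system of compact Hausdorff spaces for the constructible topology. Its limit is empty, so one of its terms is empty.
\end{proof}

\subsection{D\'evissage}\label{ss devissage}

Fix a nonempty pure classical Artin stack $X$, with a filtration as in corollary \ref{split}(1).

\begin{lemma}\label{devissage}
Let $R$ be discrete and let $F\in X^\otimes(R)$. Let $\Gcal$ be a class of discrete $R$-algebras which contains $A$ in each of the following cases:
\begin{enumerate}[\normalfont(i)]
\item $F_A$ lifts to some $Z_j$;
\item $A/I\in\Gcal$ for a nilpotent ideal $I$;
\item $A/tA\in\Gcal$ and $A[1/t]\in\Gcal$ for some $t\in A$.
\end{enumerate}
Then $\Gcal$ contains every discrete $R$-algebra.
\end{lemma}
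\begin{proof}
We show by induction on $j$ that $A\in\Gcal$ if $F_A$ lifts to $X_j$. For $j=0$ we have $A=0$, and (i) applies. Otherwise let $J_0=(g_1,\dots,g_s)\subseteq J\subseteq A$ be the ideals that lemma \ref{locus} attaches to $Z_j\subseteq X_j$. Then $A/J\in\Gcal$ by (i), and $A/J_0\in\Gcal$ by (ii). Each algebra $(A/(g_1,\dots,g_{l-1}))[1/g_l]$ lies in $\Gcal$ by induction. Now apply (iii) $s$ times.
\end{proof}

\begin{proposition}\label{invertible}
For every ring $R$, every monoidal transformation $\alpha:F\to F'$ between points of $X^\otimes(R)$ is invertible.
\end{proposition}
\begin{proof}
The cofiber of $\alpha$ takes connective values. So we may assume that $R$ is discrete, and the class of $A$ with $\alpha_A$ invertible satisfies (ii) and (iii). By lemma \ref{devissage} we may therefore assume that $F'$ lifts to some $Z_j$.

Suppose that $F$ lifts to $X_l$ for some $l>j$. Let $\Kcal$ be the pushforward of $\Ocal_{X_{l-1}}$ to $X_l$, and let $J$ be the ideal attached to $F$ and $Z_l$. We have an algebra map $F(\Kcal)\to F'(\Kcal)=R$, whose source vanishes over $R/J$. Hence $J=R$, and $F$ lifts to $X_{l-1}$. It follows that $F$, and with it $\alpha$, lifts to $X_j$.

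The algebra maps $F(\Ocal_{Z_j})\to F'(\Ocal_{Z_j})\to R$ now lift $\alpha$ to $Z_j$. This lift is invertible because $Z_j$ is split.
\end{proof}

\section{Sufficiency}

The implication (2)$\Rightarrow$(1) of theorem \ref{main} will follow from:

\begin{theorem}\label{pure}
Every pure Artin stack is Tannakian.
\end{theorem}

We first prove this for classical $n$-stacks, by induction on $n$. The case $n=0$ is covered by lemma \ref{qaff}, and the inductive step occupies \ref{ss mono} and \ref{ss epi}. In \ref{ss general} we pass to spectral stacks and to stacks which are not pure. We begin with the property that will be seen to fail in the absence of (c).

\begin{lemma}\label{cohesive}
Every pure Artin stack $X$ is cohesive.
\end{lemma}
\begin{proof}
Only \'etale type needs an argument. In this case the diagonal of $X$ is relatively Deligne--Mumford, and so is any atlas $U\to X$. Let $A=\lim A_i$ be one of the limit diagrams in the definition of cohesiveness. Since the diagonal is Deligne--Mumford, the map $X(A)\to\lim X(A_i)$ is a monomorphism, and remains one after flat base change.

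A point of the target gives compatible Deligne--Mumford stacks $U\times_X\Spec A_i$, fppf over $A_i$. By topological invariance of the \'etale site, they have compatible affine \'etale covers $\Spec A_i'$. Then $A'=\lim A_i'$ is fppf over $A$, and over $A'$ our point comes from $U(A')$. By descent it lies in $X(A)$.
\end{proof}

\subsection{Full faithfulness}\label{ss mono}

Here and in \ref{ss epi}, $X$ is a nonempty pure classical $n$-stack with $n\geq1$, and $q:U\to X$ is a smooth atlas. We assume that pure classical $(n-1)$-stacks are Tannakian. If $Y\to X$ is a map from a quasi-compact quasi-separated classical scheme, then $U\times_XY$ is a pure classical $(n-1)$-stack, since its groups $\pi_i$ are the groups $\pi_{i+1}$ of $X$.

\begin{proposition}\label{mono}
The map $X\to X^\otimes$ is a monomorphism.
\end{proposition}
\begin{proof}
By descent it suffices to prove that $W=U\times_XU\to W'=U\times_{X^\otimes}U$ is an equivalence. Regard it as a map $\varphi$ of functors on $\Ocal(U)$-algebras, using the first projection. Both functors are cohesive.

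Both also preserve the limits in parts (1) and (2) of proposition \ref{noetherian}. Indeed, $W$ is finitely presented over $U$. By corollary \ref{split}(2) it is affine over a pure noetherian $(n-1)$-stack, to which that proposition applies. The fibers of $W'\to U\times U$ are spaces of monoidal isomorphisms between pullback functors. These preserve gluing squares because $\Mod$ does, and preserve limits of towers by propositions \ref{completion} and \ref{invertible}.

Let $\Gcal$ consist of the discrete $\Ocal(U)$-algebras $A$ such that $\varphi$ is an equivalence on all $A$-algebras. We check the conditions of lemma \ref{devissage} for $F=q^*$. Condition (i) holds because $Z_j$ and $Z_j\to X$ are Tannakian. Condition (ii) follows from lemma \ref{nil}.

For (iii), let $B$ be an $A$-algebra. Put $B_m=B\otimes_{\ZZ[t]}\ZZ[t]/t^m$ and $\widehat B=\lim B_m$. By lemma \ref{nil}, $\varphi$ is an equivalence at each $B_m$, and hence at $\widehat B$. It is one at $B[1/t]$ and $\widehat B[1/t]$ by assumption. The gluing square for $B\to\widehat B$ shows that it is one at $B$.
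\end{proof}

\subsection{Essential surjectivity}\label{ss epi}

Fix $F\in X^\otimes(R)$, and call an $R$-algebra $A$ \emph{good} if $F_A$ lies in $X(A)$. By proposition \ref{mono} this is an fppf local condition. By lemmas \ref{nil} and \ref{cohesive}, $A$ is good as soon as $\pi_0A/I$ is good for some nilpotent ideal $I$.

Put $T=U\times_{X^\otimes}\Spec R$. A point of $T(A)$ consists of a point $u\in U(A)$ and a monoidal isomorphism $F_A\simeq u^*q^*$. In particular $T$ sends gluing squares to pullbacks. If $A$ is good then $T_A=U\times_X\Spec A$. Thus a discrete algebra is good if and only if $T$ has a point over some \'etale cover of it.

\begin{proposition}\label{gluing}
Let $R$ be discrete and $t\in R$. If $R/tR$ and $R[1/t]$ are good, so is $R$.
\end{proposition}

Every \'etale cover of $R/tR$ is induced by an \'etale $R$-algebra, which together with $R[1/t]$ covers $R$. So we may assume that $T(R/tR)$ is nonempty. We keep these hypotheses in the next three lemmas.

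\begin{lemma}\label{finitary}
The ring $R^c=\lim R/t^mR$ is good. If a filtered colimit of discrete $R$-algebras is good, then one of its terms is good.
\end{lemma}
\begin{proof}
Each $R/t^mR$ is good, and $T$ is smooth over it. Our point therefore extends to a compatible system of points of $T(R/t^mR)$. This gives $u\in U(R^c)$ and, by proposition \ref{completion}, a monoidal transformation $F_{R^c}\to u^*q^*$. It is invertible by proposition \ref{invertible}, so $R^c$ is good.

Let $R_m=R\otimes_{\ZZ[t]}\ZZ[t]/t^m$ and $\widehat R=\lim R_m$. The surjection $\pi_0\widehat R\to R^c$ has kernel $\lim^1\pi_1R_m$. The action of $\pi_0\widehat R$ on this kernel factors through $R^c$, so the kernel has square zero. Hence $\widehat R$ is good.

For a discrete $R$-algebra $A$ put $A'=\tau_{\leq1}(A\otimes_R\widehat R)$. The cofiber of $t$ on $A\otimes_R\widehat R$ is the same as on $A$, and so is $1$-truncated. Hence $t$ acts invertibly on $\pi_j(A\otimes_R\widehat R)$ for $j\geq2$, and $A\to A'$ defines a gluing square. We obtain
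\[
T(A)=T(A')\times_{T(A'[1/t])}T(A[1/t]).
\]
Over $\widehat R$ and over $R[1/t]$ the functor $T$ is an Artin stack almost of finite presentation, so there it preserves filtered colimits of $1$-truncated algebras. It follows that $T$ preserves filtered colimits of discrete $R$-algebras. Since \'etale covers descend to a finite stage, the lemma follows.
\end{proof}

We record three consequences, for discrete $R$-algebras. First, $A$ is good if its quotient by a nil ideal is good. Second, $A$ is good if all its strict henselizations are. Third, a valuation ring is good if a faithfully flat algebra over it is. For the last point, the finitely generated subalgebras are faithfully flat, and a flat algebra of finite type over a valuation ring is finitely presented \cite{RG}.

\begin{lemma}\label{valuation}
Every valuation ring $V$ over $R$ is good.
\end{lemma}
\begin{proof}
We may assume that the fraction field of $V$ is algebraically closed, and that $t$ is neither zero nor a unit in $V$. Then $\mathfrak p=\bigcap t^mV$ is prime, and $V_{\mathfrak p}=V[1/t]$ is good. The $t$-adic completion of $V/\mathfrak p$ is a valuation ring which is faithfully flat over $V/\mathfrak p$. It is an $R^c$-algebra, so $V/\mathfrak p$ is good.

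Both $V/\mathfrak p$ and $V_{\mathfrak p}$ are strictly henselian, and $T$ is smooth and surjective over them. We may thus choose a point of $T(V/\mathfrak p)$ and extend its image in $T(\kappa(\mathfrak p))$ to $V_{\mathfrak p}$. Since $t$ acts invertibly on $\mathfrak p$, the map $V\to V/\mathfrak p$ defines a gluing square. The two points glue to a point of $T(V)$.
\end{proof}

\begin{lemma}\label{blowup}
Let $A$ be a discrete $R$-algebra and $a,b\in A$. If $A[z]/(az-b)$ and $A[z]/(bz-a)$ are good, then $A$ is good.
\end{lemma}
\begin{proof}
We may assume that $A$ is strictly henselian and that $a,b$ are not units. The two algebras are the charts of the classical closed subscheme $Y=\{az_0=bz_1\}\subseteq\PP^1_A$. Hence $F$ defines a map $Y\to X$, and $T_Y=U\times_XY$ is a pure $(n-1)$-stack, smooth over $Y$. The ring $A/(a,b)$ is good and strictly henselian. So the restriction of $T_Y$ to $\PP^1_{A/(a,b)}\subseteq Y$ is pulled back from a smooth stack over $A/(a,b)$ which has a section.

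We claim that $T_Y\to Y$ has a section. Write $A$ as the filtered colimit of the strict henselizations $A_\alpha$ of its finitely generated subrings containing $a,b$, at the contractions of the maximal ideal. In rational type, use finitely generated $\QQ$-subalgebras instead. Define $Y_\alpha\subseteq\PP^1_{A_\alpha}$ by the same equation. For large $\alpha$, the stack $T_Y$ descends to a smooth $(n-1)$-stack $T_\alpha\to Y_\alpha$, together with the above description modulo $(a,b)$. By corollary \ref{split}(2) and induction we may assume that $T_\alpha$ is Tannakian.

Let $\mathfrak m$ be the maximal ideal of $A_\alpha$ and $\kappa$ its residue field. Over the closed fiber $\PP^1_\kappa$ we have a section $s$ such that the algebraic cotangent complex $s^*L_{T_\alpha/Y_\alpha}$ is a finite sum of objects $\Ocal[-j]$ with $j\geq0$. The obstructions to extending $s$ to the infinitesimal neighborhoods lie in sums of groups
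\[
H^{1+j}(\PP^1_\kappa,\ \mathfrak m^l\Ocal_{Y_\alpha}/\mathfrak m^{l+1}\Ocal_{Y_\alpha}).
\]
These vanish because the coefficient sheaves are globally generated. By proposition \ref{noetherian}(3), the resulting formal section comes from a section over $Y_\alpha\otimes_{A_\alpha}\widehat{A_\alpha}$. The ring $A_\alpha$ is excellent and henselian, so Artin approximation gives a section over $Y_\alpha$. This proves the claim.

The ideal of $Y$ is a quotient of $\Ocal(-1)$, and $H^1(\PP^1_A,-)$ is right exact. It follows that the derived global sections of $\Ocal_Y$ are a discrete quotient $A/\mathfrak n$. Thus $U(Y)=U(A/\mathfrak n)$, and $\Mod_{A/\mathfrak n}\to\QCoh(Y)$ is fully faithful by the projection formula. So $T(A/\mathfrak n)=T(Y)$ is nonempty. As $Y\to\Spec A$ is surjective, $\mathfrak n$ is a nil ideal, and $A$ is good.
\end{proof}

\begin{proof}[Proof of proposition \ref{gluing}]
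Suppose that $R$ is not good. By lemma \ref{blowup}, any two elements of a discrete algebra which is not good become comparable under divisibility in a further such algebra. By lemma \ref{finitary}, these algebras are closed under filtered colimits. Transfinite iteration produces one in which any two elements are comparable. It is nonzero, so its reduction is a valuation ring. This reduction is not good, contradicting lemma \ref{valuation}.
\end{proof}

Lemma \ref{devissage} now applies to the class of good algebras. So every point of $X^\otimes$ over a discrete ring lies in $X$, and therefore so does every point. With proposition \ref{mono}, this completes the induction.

\subsection{Spectral stacks and mixed characteristic}\label{ss general}

\begin{proof}[Proof of theorem \ref{pure}]
Let $X$ be pure. We have shown that $X^\cl$ is Tannakian. If $R$ is discrete and $F\in X^\otimes(R)$, then $\pi_0F(\pi_0\Ocal_X)=R$, so $F$ lifts to $X^\cl$. By lemma \ref{immersions}, $X\times_{X^\otimes}\Spec R\to\Spec R$ is an equivalence. Lemmas \ref{nil} and \ref{cohesive} extend this to arbitrary $R$.
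\end{proof}

\begin{proof}[Proof of theorem \ref{main}, {\normalfont(2)$\Rightarrow$(1)}]
Let $X^\circ$ be the set of points where $\pi_i$ is \'etale for all $i\geq2$. For a smooth atlas $U\to X^\cl$, its preimage is the locus where the algebraic cotangent complex $L_{U/X^\cl}$, which is perfect, is a vector bundle. Thus $X^\circ$ is a quasi-compact open substack. By (c) it contains all points of positive characteristic. Both $X^\circ$ and $X_\QQ$ are pure, hence Tannakian, and their maps to $X$ are Tannakian. So it suffices to show that each $F\in X^\otimes(R)$ lifts to one of them, fpqc locally on $R$.

Over $R\otimes\QQ$ it lifts to $X_\QQ$. Next, lift $F_{\pi_0R}$ to $X^\cl$, and filter $X^\cl$ through $(X^\circ)^\cl$ using proposition \ref{gerbes} and corollary \ref{filtration}. Repeated use of lemma \ref{locus} gives a quasi-compact open $\Omega\subseteq\Spec R$ with two properties. Over $\Omega$, the functor $F_{\pi_0R}$ lifts to $(X^\circ)^\cl$. Over each residue field outside $\Omega$, it lifts to a stratum disjoint from $X^\circ$.

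Such a stratum lies over $\QQ$, so those residue fields have characteristic zero. Hence $\Omega$ and $\Spec(R\otimes\QQ)$ form an fpqc cover. Finally, let $\Ccal$ be the complex attached to $X^\circ\subseteq X$ in lemma \ref{immersions}. Over $\Omega$, the module $F(\Ccal)$ is bounded below and vanishes after base change to $\pi_0R$. So it vanishes, and $F$ lifts to $X^\circ$ there.
\end{proof}

\begin{proof}[Proof of corollary \ref{relative}]
By \cite[theorem 1.0.5]{Ste}, global sections identify sheaves of complete Grothendieck prestable categories on $S$ with modules over $\QCoh(S)^\cn$ in such categories. Pushforward of these sheaves commutes with base change \cite[section 3.2]{Ste}. Hence $\QCoh(X_R)^\cn$ is the completed tensor product of $\QCoh(X)^\cn$ and $\Mod_R^\cn$ over $\QCoh(S)^\cn$. Defining $X^\otimes$ as before, and using $S=S^\otimes$, we get $(X_R)^\otimes=X^\otimes\times_S\Spec R$. By theorem \ref{main}, the map $X\to X^\otimes$ is an equivalence over the cover $\Spec R\to S$, and so it is an equivalence.
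\end{proof}

\section{Necessity}

It remains to prove (1)$\Rightarrow$(2) in theorem \ref{main}. We obtain (a) and (b) in \ref{ss special} from the theory of affine stacks, and (c) in \ref{ss etale} from deformation theory.

Suppose that $X^\sharp$ is Tannakian, and let $x\in X(k)$. We may take $k$ algebraically closed. Choose a total gerbe $Z\subseteq X^\cl$ through $x$ as in proposition \ref{gerbes}. The map $Z\times_{\pi_0Z}\Spec k\to X$ is Tannakian by lemma \ref{immersions}, and preserves the homotopy groups at $x$. We may therefore assume that $X$ is a pointed connected classical Artin stack over $k$, with atlas $x:\Spec k\to X$.

\subsection{Affineness and unipotence}\label{ss special}

\begin{proposition}\label{special}
The group $\pi_1(X,x)$ is affine, and $\pi_i(X,x)$ is unipotent for $i\geq2$.
\end{proposition}
\begin{proof}
We work with fpqc sheaves on discrete $k$-algebras. Let $G=\Omega_xX$, let $\Spec R^\bullet\to G$ be a smooth affine hypercover, and put $B=\operatorname{Tot}R^\bullet$. For an $E_\infty$-algebra $C$ over $k$, not necessarily connective, put
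\[
\Acal(C)=\lim_d\Nat^\otimes(x^*,\,C\otimes_k\tau_{\leq d}x^*),
\]
where the functors go from $\QCoh(X)^\cn$ to $\Mod_k$.

For discrete $R$, this is the space of monoidal endomorphisms of $x_R^*$. These are all invertible. Indeed, they are invertible on coherent sheaves, which on $X$ are dualizable. They are thus invertible on the heart, and then everywhere because $x_R^*$ is t-exact. Hence $\Acal(R)=G^\sharp(R)$.

Tensoring with a bounded $k$-module commutes with the totalization defining $B$, so $\Acal(B)=\operatorname{Tot}G^\sharp(R^\bullet)$. The tautological point of this space gives a retraction of $G^\sharp\to\Spec B$. Here $\Spec B$ is the affine stack attached to the cosimplicial algebra $R^\bullet$ in \cite{ToenA}.

Let $H=H^0(B)=\Ocal(\pi_0G)$. Each $H^j(B)$ is a Hopf module over $H$, and so is a free $H$-module. The fiber of $\Spec B\to\Spec H$ over the identity is therefore the spectrum of an augmented cosimplicial algebra $B_1=B\otimes_Hk$ with $H^0(B_1)=k$. By \cite[th\'eor\`eme 2.4.5]{ToenA}, such a spectrum is connected, and its homotopy sheaves are unipotent group schemes.

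For $i\geq1$, the group $\pi_iG$ is a retract of $\pi_i\Spec B=\pi_i\Spec B_1$, so it is unipotent. Let $N$ be the kernel of $\pi_0G\to\Spec H$. The inclusion of the preimage of $N$ into $G^\sharp$ factors through the connected stack $\Spec B_1$, so $N$ is trivial. Since $\pi_0G/N=\Spec H$ by the affinization theorem \cite[III.3.8]{DG}, the group $\pi_0G$ is affine.
\end{proof}

\subsection{The obstruction in positive characteristic}\label{ss etale}

Since $X^\sharp=X^\otimes$ is cohesive, the next result completes the proof of theorem \ref{main}.

\begin{theorem}\label{obstruction}
Let $X$ be a pointed connected classical Artin stack over an algebraically closed field $k$ of characteristic $p$, satisfying {\normalfont(a)} and {\normalfont(b)}. If $X^\sharp$ is cohesive, then $\pi_iX$ is \'etale for all $i\geq2$.
\end{theorem}

For a pointed affine $k$-scheme $S$, let $\mathbb L_S$ be the fiber at the base point of its $E_\infty$ cotangent complex over $k$.

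\begin{lemma}\label{taq}
Let $P\subseteq Q$ be a closed subgroup of an affine group scheme of finite type over $k$. If $P$ is not \'etale, then $\pi_j\mathbb L_Q\to\pi_j\mathbb L_P$ is nonzero for arbitrarily large $j$.
\end{lemma}
\begin{proof}
Let $E=\Spec k[\epsilon]/\epsilon^2$. Choose a nonzero tangent vector $E\to P$ at the identity, and a function $Q\to\mathbb A^1$ which restricts to $\epsilon$. It suffices to treat the composite $\mathbb L_{\mathbb A^1}\to\mathbb L_E$.

This composite is the cofiber of the endomorphism of $\mathbb L_{\mathbb A^1}$ induced by squaring. Squaring factors through the multiplication $\mathbb A^2\to\mathbb A^1$, which is constant on both axes and so induces the zero map $\mathbb L_{\mathbb A^1}\to\mathbb L_{\mathbb A^1}\oplus\mathbb L_{\mathbb A^1}$. Hence $\pi_*\mathbb L_{\mathbb A^1}\to\pi_*\mathbb L_E$ is injective. Finally, $\mathbb L_{\mathbb A^1}\simeq k\otimes_{\mathbb S}\ZZ$ by \cite[proposition 3.2]{RR}, and this has homotopy in arbitrarily large degrees.
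\end{proof}

\begin{proof}[Proof of theorem \ref{obstruction}]
All points and fiber products are taken over $k$. By lemma \ref{qaff}, the classifying stack $BH$ of an affine group scheme $H$ of finite type is a cohesive fpqc sheaf. Since sheafification is left exact, the hypotheses pass from $X$ to its universal cover $X\times_{B\pi_1X}\Spec k$. When $X$ is simply connected they also pass to $\Omega X$. If the theorem fails, we may thus assume that $\pi_1X$ is trivial, that $P=\pi_2X$ is not \'etale, and that $\pi_iX$ is \'etale for $i>2$.

Put $G=\Omega X$. Looping $X\to K(P,2)$ gives an \'etale surjective homomorphism $G\to BP$. Being commutative and unipotent, $P$ embeds in a product $Q$ of groups of truncated Witt vectors \cite[V.1.2]{DG}. As $Q$ is an iterated extension of copies of $\GG_a$, every $Q$-torsor over a discrete $k$-algebra is trivial.

Let $H$ be $P$ or $Q$, let $A$ be a discrete $k$-algebra, and let $d\geq1$. By cohesiveness of $BH$, the fiber of $BH(A\oplus A[d+1])\to BH(A)$ over the trivial torsor is the fiber of $H(A\oplus A[d+2])\to H(A)$ over the identity. So $H$-torsors over $A\oplus A[d+1]$ with a trivialization over $A$ are classified by $\Hom_k(\pi_{d+2}\mathbb L_H,A)$, naturally in $H$ and $A$. If the underlying torsor is trivial then its class vanishes, since $H(A\oplus A[d+1])\to H(A)$ has a section.

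By lemma \ref{taq}, for some $d\geq1$ there is a $P$-torsor over $D=k\oplus k[d+1]$, trivialized over $k$, whose induced $Q$-torsor has a nonzero class $c$. Since $G\to BP$ is \'etale, this torsor lifts to a point $\eta\in G(D)$. Let $R=k\times_Dk=k\oplus k[d]$. As $X^\sharp$ is cohesive, $\eta$ glues two copies of the base point to a point $\xi\in X^\sharp(R)$.

The map $\Spec k\to X^\sharp$ is an fpqc cover. So $\xi$ becomes isomorphic to the base point over some faithfully flat $R$-algebra $R'$. Let $A_0$ and $A_1$ be the base changes of $R'$ along the two projections $R\to k$. They are faithfully flat over $k$, hence discrete and nonzero. Put
\[
D'=R'\otimes_RD=A_0\otimes_kD=A_0\oplus A_0[d+1].
\]
The trivialization of $\xi$ provides elements $g_0\in G^\sharp(A_0)$ and $g_1\in G^\sharp(A_1)$ such that $\eta=g_1^{-1}g_0$ in $\pi_0G^\sharp(D')$. The $Q$-torsors induced by $g_0$ and $g_1$ are trivial, because $A_0$ and $A_1$ are discrete. Hence the $Q$-torsor induced by $\eta$ is trivial over $D'$. This means that $c$ vanishes in $\Hom_k(\pi_{d+2}\mathbb L_Q,A_0)$, which is impossible since $A_0\neq0$.
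\end{proof}

\end{document}
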